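\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{informaltheorem}{Informal Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{openproblem}{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\ppad}{\ensuremath{\mathsf{PPAD}}}
\newcommand{\pls}{\ensuremath{\mathsf{PLS}}}
\newcommand{\cls}{\ensuremath{\mathsf{CLS}}}
\newcommand{\cpls}{\ensuremath{\mathsf{CPLS}}}
\newcommand{\tfnp}{\ensuremath{\mathsf{TFNP}}}
\newcommand{\minmax}{\textsc{2D-min-max}}
\newcommand{\potential}{\textsc{Planar-Potential}}
\newcommand{\pigeon}{\textsc{Bijective-Pigeon}}
\newcommand{\colpls}{\textsc{Coloured-PLS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

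\title{Equilibrium Points of Planar Potentials and Two-Dimensional\\ Min-Max are Complete for $\ppad\cap\cpls$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of two problems: computing an equilibrium point of a generalized potential in the plane, and computing a first-order solution of a smooth min-max problem in two variables. Both were known to be \cls-hard and to lie in \ppad. We prove that both are complete for $\ppad\cap\cpls$, where \cpls\ (coloured polynomial local search) is a class that originates in bounded arithmetic. Relative to an oracle, this intersection lies strictly between \cls\ and \ppad. In the black-box model, therefore, the two problems neither reduce to local search nor are \ppad-hard.

For the upper bound, we sweep the plane by a line and follow a persistence pair whose two extrema move in opposite directions. For the lower bound, we use a coloured local search instance to erase such pairs, which removes the obstruction to embedding a \ppad\ instance in a planar gradient field.
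\end{abstract}

\section{Introduction}

Imagine a smooth landscape that has two summits and falls away in every direction. Somewhere there must be a third point at which the ground is level. In the language of electrostatics, the landscape is the potential of two positive charges, and the third point is an \emph{equilibrium point}, where the force vanishes.

Ghosh, Goldberg and Hollender~\cite{GGH25} showed that approximate equilibrium points of the Coulomb potential can be found in polynomial time in fixed dimension. They then considered \emph{generalized potentials}. These are arbitrary smooth functions that only behave like a Coulomb potential near the charges and far away from them. An equilibrium point still exists, and they proved that finding one lies in \ppad\ and is \cls-hard, already for two charges in the plane. They asked whether the problem is \cls-complete, \ppad-complete, or of intermediate complexity~\cite[Open Problem~3]{GGH25}.

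Their lower bound comes from a second problem with the same gap: given a smooth $f\colon[-1,1]^2\to\mathbb R$, find an approximate Karush--Kuhn--Tucker (KKT) point of $\min_{x_1}\max_{x_2}f(x_1,x_2)$. This is the smallest case of nonconvex-nonconcave min-max optimization. It lies in \ppad~\cite{DSZ21} and is \cls-hard~\cite{KPSZ26}, and its classification is described in~\cite{GGH25} as a major open problem.

\paragraph{\bf Contribution.}
We classify both planar problems. The answer involves the class \cpls\ of Kraj\'i\v{c}ek, Skelley and Thapen~\cite{KST07}. It extends \pls\ to local search in which the validity of a state is a universal statement: a counterexample (a ``colour'') can be checked efficiently, but validity itself cannot.

\begin{informaltheorem}
Computing an approximate equilibrium point of a generalized potential in the plane, and computing an approximate KKT point of a min-max problem in two variables, are both complete for $\ppad\cap\cpls$.
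\end{informaltheorem}

In particular, the two problems are equivalent, which answers another question from~\cite{GGH25}. Hardness holds for two charges of the same sign, and membership holds for any number of charges of any signs.

Recall that $\cls=\ppad\cap\pls$~\cite{FGHS22}. Thus minimizing over a square and solving a min-max problem over a square differ exactly by the passage from \pls\ to \cpls. This difference, and the difference from \ppad, are real in the black-box model.

\begin{informaltheorem}
Relative to an oracle, $\cls\subsetneq\ppad\cap\cpls\subsetneq\ppad$. No black-box reduction can show that either problem lies in \pls, or that either problem is \ppad-hard.
\end{informaltheorem}

Our results concern the plane only, and the upper bound uses planarity in an essential way. An unconditional separation without an oracle would imply $\mathsf P\ne\mathsf{NP}$, but one can ask for conditional evidence.

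\begin{openproblem}
Is there a standard cryptographic assumption under which $\ppad\cap\cpls$ remains hard for algorithms that may call a \pls\ solver?
\end{openproblem}

\subsection{Technical Overview}

This overview is informal. We view the first coordinate as time and the function as a one-dimensional profile that evolves. The local maxima of a profile are its \emph{ridges} and the local minima are its \emph{valleys}. Away from critical points, each of them is either rising or falling.

\subsubsection{Membership}

\paragraph{\bf Attempt 1: Follow the highest ridge.}
In a min-max instance without boundary solutions, the highest ridge falls at the start and rises at the end. It need not pass through a critical point, because a rising ridge may simply overtake a falling one.

\paragraph{\bf Attempt 2: Follow a ridge and a valley.}
When this happens, the valley between the two ridges moves in the opposite direction to one of them. We can follow this ridge and this valley, forward or backward in time, so that their difference in height shrinks. However, the ridge may disappear, and the ridge that replaces it may be much higher.

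\paragraph{\bf Our solution: Unbalanced persistence pairs.}
We insist that the ridge and the valley form a persistence pair, which in particular forbids higher or lower points between them. Such a pair can always be continued without increasing its difference in height, until we reach a saddle. Being a persistence pair is a universal statement, and this is why the argument lands in \cpls.

\subsubsection{Hardness}

A \ppad\ instance is a purported bijection between $N+1$ and $N$ objects. We use it to turn $N+1$ identical ridge-valley pairs into $N$. The difficulty is to dispose of the other pairs. A falling ridge with a rising valley can be created together with a pair of the opposite type. Cancelling the two later requires the rising valley to be the deeper of the two valleys, and as time passes it no longer is.

We get around this by replacing the rising valley with exponentially many narrow lanes, one for each colour. A lane is deep when its colour is present. If we know one colour that is present, we can cancel the whole block and create it again with new deep lanes. Blocks therefore behave like nodes of a \cpls\ instance. A second use of the bijection lets us merge nodes, and merging lets us move them past each other. At the end every block has a known colour and can be cancelled.

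\subsection{Further Related Work}

Min-max optimization was shown to be \ppad-complete under coupled constraints in~\cite{DSZ21}. For product constraints in growing dimension, Bernasconi and Castiglioni~\cite{BC26} proved \ppad-hardness. This was followed by exponential query lower bounds~\cite{BCCH26a} and by hardness for polynomials of low degree~\cite{BCCH26b,APSY26}. These constructions need many variables. For two variables, the best previous lower bound is the \cls-hardness of~\cite{KPSZ26}.

The class \cpls\ characterizes the search problems of the theory $T^2_2$~\cite{KST07}. Davis and Robere~\cite{DR23} study it, and its intersections with other coloured classes, through proof complexity. Our upper bound is similar in spirit to the result of Nguyen and Cook~\cite{NC12} that the Jordan curve theorem has bounded-depth proofs when the curve is given as a sequence.

We build on several existing ideas. Persistence pairs are from~\cite{ELZ02}, and their behaviour when two values are transposed is studied in~\cite{CEM06}. Our moves on profiles are discrete versions of the births and deaths in Cerf theory~\cite{Cer70}. Hiding unavoidable solutions inside an instance of a second problem is the strategy of~\cite{FGHS22}. Replacing a path by a bundle of copies, and merging bundles with a pigeonhole instance, is from~\cite{GHJ22}. Rerouting paths at crossings is from~\cite{CD09}, and we smooth with a box filter as in~\cite{GGH25}.

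\section{Notation and Preliminaries}

We write $[n]=\{1,\dots,n\}$. An exponentially large object is \emph{locally computable} if each of its entries can be computed from its index in polynomial time.

\subsection{The Two Problems}

Functions and their gradients are given by well-behaved arithmetic circuits, as in~\cite{FGHS22}. The input includes $\eps>0$ and a number $L$ that bounds $|f|$, $\|\nabla f\|$ and the Lipschitz constant of $\nabla f$. All numbers are in binary. We treat smoothness and boundary conditions as promises. The usual violation solutions can be added, since each estimate in Section~\ref{sec:discretize} involves only a constant number of explicit points.

\begin{definition}[\minmax]
Given $f\colon[-1,1]^2\to\mathbb R$, find an $\eps$-KKT point of $\min_{x_1}\max_{x_2}f$. This is a point at which
\begin{itemize}
\item $\partial_1f\le\eps$ unless $x_1=-1$, and $\partial_1f\ge-\eps$ unless $x_1=1$;
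\item $\partial_2f\ge-\eps$ unless $x_2=-1$, and $\partial_2f\le\eps$ unless $x_2=1$.
\end{itemize}
\end{definition}

\begin{definition}[\potential, {\cite[Appendix~B]{GGH25}}]
We are given $n\ge2$ disjoint closed discs $B_r(a_i)\subset\mathbb R^2$ with $B_{2r}(a_i)\subset B_R(0)$, signs $s_0,\dots,s_n$, a number $\delta>0$, and a function $f$ on $B_R(0)$ with the interiors of the discs $B_r(a_i)$ removed. It satisfies
\[
s_0\langle\nabla f(x),x\rangle\ge\delta\ \text{ on }\partial B_R(0),\qquad
s_i\langle\nabla f(x),x-a_i\rangle\ge\delta\ \text{ on }\partial B_r(a_i).
\]
Find a point with $\|\nabla f(x)\|\le\eps$.
\end{definition}

\subsection{The Two Classes}

The following problem is \ppad-complete; see~\cite{BCE98,BM04}.

\begin{definition}[\pigeon]
Given circuits $F\colon[N+1]\to[N]$ and $G\colon[N]\to[N+1]$, find $i$ with $G(F(i))\ne i$ or $j$ with $F(G(j))\ne j$.
\end{definition}

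\begin{definition}[\colpls]
Circuits specify a set of colours $C(u)\subseteq[\Gamma]$ for each node $u\in[n]$. Each node is either a leaf with a designated colour $e(u)$, or has a successor $s(u)>u$ and a map $g_u\colon[\Gamma]\to[\Gamma]$. Find one of the following:
\begin{itemize}
\item a colour in $C(1)$;
\item a non-leaf $u$ and a colour $\gamma\in C(s(u))$ with $g_u(\gamma)\notin C(u)$;
\item a leaf $u$ with $e(u)\notin C(u)$.
\end{itemize}
\end{definition}

The class \cpls\ consists of the \tfnp\ problems that reduce to \colpls. It contains \pls. Recall that $T^2_2$ is the theory that reasons about polynomial-time functions using the least number principle for formulas of the form $\exists y\,\forall z\,P$, where the quantifiers are bounded and $P$ is a polynomial-time predicate.

\begin{theorem}[\cite{KST07}]\label{thm:kst}
Every \tfnp\ problem whose totality is provable in $T^2_2$ lies in \cpls. This also holds relative to an oracle.
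\end{theorem}

In~\cite{KST07} the nodes are arranged in layers and each $g_u$ is the identity. Our version contains theirs. It also reduces to theirs, since $T^2_2$ proves its totality by considering the largest node without a colour. As observed in~\cite{DP11}, to prove hardness for an intersection of two classes it suffices to reduce from the task of solving one of two given instances, one of a complete problem for each class.

\subsection{Arrays}

An \emph{array} is a locally computable map $H\colon\{0,\dots,T\}\times\{0,\dots,M\}\to\mathbb Z$. Let
\[
\sigma(t,i)=\sgn\bigl(H(t+1,i)-H(t,i)\bigr),\qquad
\tau(t,i)=\sgn\bigl(H(t,i+1)-H(t,i)\bigr).
\]
The cell with corners $(t,i)$ and $(t+1,i+1)$ is \emph{regular} if
\[
\sigma(t,i)=\sigma(t,i+1)\ne0\quad\text{or}\quad\tau(t,i)=\tau(t+1,i)\ne0 .
\]
An interior vertex $(t,i)$ is \emph{regular} if
\[
\sigma(t-1,i)=\sigma(t,i)\ne0\quad\text{or}\quad\tau(t,i-1)=\tau(t,i)\ne0 .
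\]
In both cases we say that regularity holds \emph{in time} or \emph{in space}, respectively. A cell or interior vertex that is not regular is a \emph{defect}. A \emph{peak} is a vertex strictly higher than its four neighbours, and a \emph{pit} is one strictly lower. Every other defect is a \emph{saddle}. The array is \emph{fenced} if $\tau(t,0)=1$ and $\tau(t,M-1)=-1$ for all $t$.

\section{Membership in $\ppad\cap\cpls$}

\begin{theorem}\label{thm:member}
\minmax\ and \potential\ lie in $\ppad\cap\cpls$.
\end{theorem}

Membership in \ppad\ is known~\cite{DSZ21,GGH25}. We prove membership in \cpls\ in two steps.
\begin{description}
\item[Step 1:] A saddle of an array can be found in \cpls, under either of two boundary conditions.
\item[Step 2:] Both problems can be discretized into such arrays.
\end{description}

\subsection{Step 1: Unbalanced Bars}

\begin{proposition}\label{prop:array}
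Finding a saddle of a fenced array is in \cpls\ in each of the following cases:
\begin{enumerate}
\item[(a)] $\sigma(0,\cdot)=-1$ and $\sigma(T-1,\cdot)=1$;
\item[(b)] $\sigma(0,\cdot)=1$ and $\sigma(T-1,\cdot)=-1$, and we are given two vertices, each a peak or a pit.
\end{enumerate}
\end{proposition}

\begin{proof}
First extend each profile $H(t,\cdot)$ at both ends by a copy of its end entry, lowered by a large constant. The two \emph{end entries} are now lower than all other entries at all times. Next multiply $H$ by a large number and break ties by the index, so that all entries are distinct even integers. Strict inequalities are preserved, so every saddle of the new array is a saddle of the original one.

\paragraph{\bf Snapshots.}
A \emph{snapshot} gives each position $i$ a height $h(i)$ and a sign $s(i)$. We refine the array into a locally computable sequence of snapshots, padded with idle steps. To pass from time $t$ to time $t+1$, first set the signs to $\sigma(t,i)$, one at a time. Then move the entries from $H(t,i)$ to $H(t+1,i)$, one at a time, letting the moving entry visit every odd integer on its way.

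Heights within a snapshot are distinct, and entries move only in the direction of their signs. In one step, at most one pair of entries \emph{pass} each other. Their heights differ by exactly $1$ both before and after that step. We use two facts.
\begin{enumerate}
\item[(F1)] If the sign of a local maximum changes from $-$ to $+$, or that of a local minimum from $+$ to $-$, then the corresponding vertex is a saddle.
\item[(F2)] If neighbouring entries of opposite signs pass each other, then the corresponding cell is a saddle.
\end{enumerate}
Fact (F1) is immediate. For (F2), the difference of the two entries is monotone between times $t$ and $t+1$, so $\tau(t,i)\ne\tau(t+1,i)$, while $\sigma(t,i)\ne\sigma(t,i+1)$.

\paragraph{\bf Bars.}
A \emph{bar} in a snapshot is an increasing or decreasing sequence of positions $(p,r,v,q)$ such that
\[
h(p)<h(v)<h(r)<h(q),\qquad h(v)\le h(j)\le h(r)\ \text{ for all $j$ strictly between $p$ and $q$}.
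\]
We call $r$ its ridge and $v$ its valley. The bar is \emph{unbalanced} if $s(r)\ne s(v)$. Its \emph{direction} is then forward in time if $s(r)=-$, and backward otherwise. Its \emph{weight} is the pair consisting of $h(r)-h(v)$ and the number of snapshots that remain in its direction. Weights are ordered lexicographically. The following two claims are proved below.

\begin{claim}\label{cl:start}
There is a saddle or an unbalanced bar.
\end{claim}

\begin{claim}\label{cl:step}
If there is an unbalanced bar, then there is a saddle or an unbalanced bar of smaller weight.
\end{claim}

Considering an unbalanced bar of least weight, we conclude that there is a saddle.

This argument is a proof in $T^2_2$. Being an unbalanced bar is a statement with one bounded universal quantifier, so the least number principle applies to it. The proofs of the claims select the first position with a polynomial-time property, the highest or lowest entry of an interval, and the first snapshot after a given one whose highest entry is rising. These are also instances of the principle. All other steps compare a constant number of entries. Theorem~\ref{thm:kst} therefore applies. Concretely, a node is an alleged bar, and a colour is a position $j$ that refutes it.
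\end{proof}

Both claims use the following observation.

\begin{claim}\label{cl:overtake}
Suppose that entries $x<x'$ of opposite signs pass each other. Suppose also that there are positions $p<x$ and $p'>x'$ such that all other entries in $[p,p']$ are lower than both, and that $p$ and $p'$ are lower than all entries between them. Then there is a saddle, or one of the two snapshots has an unbalanced bar whose ridge is the lower of $x,x'$ and whose valley lies between $x$ and $x'$.
\end{claim}

\begin{proof}
If $x'=x+1$, apply (F2). Otherwise let $w$ be the lowest entry strictly between $x$ and $x'$. One of the two, say $x$, has a sign different from that of $w$. Take the snapshot in which $x$ is lower than $x'$. Let $p''$ be the nearest position to the left of $x$ that is lower than $w$, so that $p''\ge p$. Then $(p'',x,w,x')$ is an unbalanced bar.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:start}]
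Consider case (b), and suppose that one of the given vertices $(t,i)$ is not the highest entry of $H(t,\cdot)$. We show that $i$ belongs to a bar.

If it is a peak, walk from $i$ in each direction until reaching a higher entry or the end. Take the lowest entry on each of the two stretches, and let $v$ be the higher of these two. The stretch containing $v$ stops at an entry $q$ higher than $i$, because the end entries are the lowest and $i$ is not the highest. Let $p$ be the nearest entry lower than $v$ on the other stretch. Then $(p,i,v,q)$ is a bar. For a pit, exchange ``higher'' and ``lower''; here both stretches stop at a lower entry.

The sign of $i$ changes at time $t$. The same bar is present just before and just after this change, so it is unbalanced in one of the two snapshots.

Otherwise, both given vertices are the highest entries of their profiles. Then some snapshot with a falling highest entry precedes a snapshot with a rising highest entry. The same is true in case (a). Take two consecutive snapshots of this kind. Either the sign of the highest entry changes, and (F1) applies, or two entries of opposite signs pass each other at the top. In the latter case we apply Claim~\ref{cl:overtake} with the end entries as $p$ and $p'$.
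\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:step}]
By reversing time and flipping all signs if necessary, and by reflecting positions, we may assume that $s(r)=-$, $s(v)=+$ and $p<r<v<q$. This is not the last snapshot, where all signs agree. Consider the next step.

If it changes the sign of $r$ or $v$, apply (F1). If it does not and $(p,r,v,q)$ is still a bar, then the weight has decreased. Otherwise $r$ or $v$ and some other entry $x$ pass each other. Negating heights and signs and reflecting positions exchanges the roles of $r$ and $v$. We only use that the end entries stay outside the range of the other heights, which this symmetry preserves. So assume that $r$ and $x$ pass each other.
\begin{itemize}
\item \emph{$x=v$.} No height lies between theirs, so they are neighbours, and (F2) applies.
\item \emph{$v<x<q$.} Then $(p,r,v,x)$ is an unbalanced bar in the new snapshot.
\item \emph{$p<x<v$ and $s(x)=-$.} Then $r$ has fallen below $x$, and $(p,x,v,q)$ is an unbalanced bar in the new snapshot, with a lower ridge.
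\item \emph{$p<x<v$ and $s(x)=+$.} Apply Claim~\ref{cl:overtake} to $r$ and $x$ on the interval $[p,v]$. The valley of the resulting bar is higher than $v$, and its ridge is no higher than $r$ was.
\item \emph{$x=q$.} Then $q$ has fallen below $r$, so $s(q)=-$. Let $q'$ be the first position after $q$ whose height is outside $[h(v),h(r)]$. If $h(q')>h(r)$, then $(p,r,v,q')$ is an unbalanced bar in the new snapshot. Otherwise $(q',q,v,r)$ is one, since $h(q)=h(r)-1$.
\end{itemize}
In each case the new bar either has a smaller difference in height, or has the same difference and direction and lies one snapshot later.
\end{proof}

\subsection{Step 2: Discretization}\label{sec:discretize}

Let $g$ have an $L'$-Lipschitz gradient. Sample it on a grid of spacing $\eta$ and let $H=\lfloor4g/\eta^2\rfloor$. The difference of $H$ along an edge, multiplied by $\eta/4$, is within $(2L'+1)\eta$ of the corresponding partial derivative of $g$ at every corner of an adjacent cell. At a defect, two such differences in each direction fail to have the same strict sign. Hence a defect gives a point with
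\begin{equation}\label{eq:small}
\|\nabla g\|_\infty\le(2L'+1)\eta .
\end{equation}

\paragraph{\bf Min-max.}
Take $g=f$ and $(2L+1)\eta\le\eps$. Add one layer around the array by setting
\begin{equation}\label{eq:extend}
H(t,i)=H(\bar t,\bar\imath)+|t-\bar t|-|i-\bar\imath|,
\end{equation}
where $(\bar t,\bar\imath)$ is the nearest vertex of the original array. The result is fenced, satisfies (a), and all its new cells are regular. A defect at a vertex with $t=0$ has $\sigma(0,i)\ne-1$, so $\partial_1f\ge-\eps$ there. This is the KKT condition for $x_1=-1$. The other three sides are symmetric. Together with~\eqref{eq:small}, this shows that every defect gives an $\eps$-KKT point.

\paragraph{\bf Potentials.}
Negating $f$ if necessary, assume $s_0=-1$. Choose disjoint collars along the boundary circles, thin enough that the boundary conditions hold on them with $\delta/2$ in place of $\delta$.

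On the collar of $B_r(a_i)$, put $u=\|x-a_i\|^2$. Let $\theta(u)$ be a cubic that increases from $0$ to $1$ across the collar, with zero derivative at both ends. Define
\[
g=\theta f+(1-\theta)g_i,\qquad g_i=s_i(u-K),
\]
where $K$ is large enough that $s_i(f-g_i)>0$ on the collar. Inside the disc, let $g=g_i$. On the collar we have
\[
s_i\langle\nabla g,x-a_i\rangle
=\theta s_i\langle\nabla f,x-a_i\rangle+2u(1-\theta)+2u\theta's_i(f-g_i)\ge\min(\delta/2,\,2r^2).
\]
In the same way, blend $f$ into $-\|x\|^2-K$ across the outer collar, and use this function outside $B_R(0)$. Elsewhere let $g=f$.

The gradient of $g$ is Lipschitz with a computable constant. It is bounded away from zero by a computable amount on the collars, outside $B_R(0)$, and on each $B_r(a_i)\setminus B_{r/2}(a_i)$. Sample $g$ on a square containing $B_{2R}(0)$, with $\eta$ small and such that all the $a_i$ are grid points. Within $B_r(a_i)$ the array is an exact quadratic, whose only defect is a peak or pit at $a_i$. The array is fenced and satisfies (b). By~\eqref{eq:small}, every saddle gives a point at which $g=f$ locally and $\|\nabla f\|\le\eps$. This completes the proof of Theorem~\ref{thm:member}.\qed

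\section{Hardness for $\ppad\cap\cpls$}

\begin{theorem}\label{thm:hard}
\minmax\ and \potential\ are hard for $\ppad\cap\cpls$. This holds for min-max instances without KKT points on the boundary, and for potentials with $n=2$ and $s_0=s_1=s_2=-1$.
\end{theorem}

Fix an instance of \pigeon\ and an instance of \colpls. In this section, a \emph{solution} is a solution of either one. The proof has four steps.
\begin{description}
\item[Step 1:] We recast the two instances as a process on a row of colour sets.
\item[Step 2:] We use this process to erase a pattern of four extrema from a profile.
\item[Step 3:] We use erasure and the bijection to turn a falling ridge into a rising one.
\item[Step 4:] We convert the resulting sequence of profiles into a smooth function.
\end{description}

A \emph{script} is a locally computable sequence of states in which every step is idle, legal, or marked as a \emph{fault}. From the index of a fault we must be able to compute a solution in polynomial time.

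All our scripts consist of a constant number of nested loops. We pad iterations to a fixed length, so that the index of a step determines the loop counters. The state at the start of each iteration is given explicitly in terms of these counters. If an iteration is a fault, we jump directly to the state prescribed for the next one. These conventions make all our sequences locally computable.

\subsection{Step 1: Rows of Colour Sets}

\begin{lemma}\label{lem:tokens}
There is a script of subsets of $[4N+2]$, viewed as positions of tokens, that leads from $[N+1]$ to $[N]$. A legal step moves one token to an adjacent empty position.
\end{lemma}

\begin{proof}
Spread the tokens to positions $2,4,\dots,2(N+1)$. Call position $2(N+1+j)$ hole $j$. After round $i\in[N+1]$, the tokens are at the positions $2i'$ with $i<i'\le N+1$, and in the holes $j$ with $G(j)\le i$ and $F(G(j))=j$.

If $G(F(i))\ne i$, then round $i$ is a fault. Otherwise the round must carry one token from $2i$ to the empty hole $F(i)$. To advance it from an odd position $k$ to $k+2$, move it twice if $k+1$ is empty. If $k+1$ is occupied, move that token to $k+2$ and let the token at $k$ take its place.

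After the last round, go through the holes. An empty hole $j$ satisfies $F(G(j))\ne j$, and we fill it by a fault. Finally, move the $N$ tokens to $[N]$.
\end{proof}

Let $U=[\Gamma]\cup[\Gamma]^2$. A \emph{row} is a sequence $(X_1,\dots,X_K)$ of subsets of $U$, whose indices we call \emph{slots}. We allow two kinds of steps.
\begin{itemize}
\item An \emph{exchange} swaps two adjacent sets, a specified one of which equals $U$.
\item A \emph{recolouring} replaces each $X_y$ by a set $X'_y$, and comes with maps $\pi_y\colon U\to U$. A \emph{failure} is a pair $(y,\gamma)$ with $\gamma\in X'_y$ and $\pi_y(\gamma)\notin X_y$.
\end{itemize}
Note that a slot holding $U$ can be recoloured to any set without failure.

\begin{lemma}\label{lem:rows}
There is a locally computable sequence of exchanges and recolourings from $(\emptyset,U,\dots,U)$ to $(U,\dots,U)$ in which every failure yields a solution in polynomial time.
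\end{lemma}

\begin{proof}
Divide the row into $n$ \emph{bundles} of $5N+2$ slots each. A bundle \emph{carries} $X$ if its first $N$ slots hold $X$ and its other slots hold $U$. We build three operations.

\paragraph{\bf Merging.}
If two adjacent bundles carry $(X,X)$, we can make them carry $(X,Y)$ or $(Y,X)$, for any $Y$. Treat the $2N$ slots holding $X$ as tokens and the other slots as empty, so that moving a token is an exchange. Move all tokens to the start of the left bundle. Apply Lemma~\ref{lem:tokens} to the last $N+1$ of them, and repeat this $N$ times. A fault of that lemma becomes a recolouring with identity maps, and any failure in it is answered by the solution that the fault provides. Move the remaining $N$ tokens to the desired bundle, and recolour the first $N$ slots of the other one to $Y$.

\paragraph{\bf Swapping.}
For $X,Y\subseteq[\Gamma]$, we can change $(X,Y)$ into $(Y,X)$. Put
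\[
Z_k=(X\cap[k])\cup(X\times Y),\qquad 0\le k\le\Gamma .
\]
Recolour both bundles to $Z_0=X\times Y$, using the two projections, and merge to obtain $(Y,Z_0)$. For $k=1,\dots,\Gamma$ we pass from $(Y,Z_{k-1})$ to $(Y,Z_k)$ as follows. If $k\notin X$, there is nothing to do. If $k\in X$, recolour $Z_{k-1}$ to $Y$ using $\gamma\mapsto(k,\gamma)$, and merge $(Y,Y)$ into $(Y,Z_k)$. Finally, recolour $Z_\Gamma$ to its subset $X$. Outside the merges, none of these recolourings has a failure.

\paragraph{\bf Processing the nodes.}
First recolour so that bundle $u$ carries $C(u)$ for every $u$. A failure can only occur in slot $1$, and it gives a colour in $C(1)$. Then, for $u=1,\dots,n$, we make bundle $u$ carry $[\Gamma]$ and leave the others unchanged.

If $u$ is a leaf, recolour with the constant map $e(u)$. Otherwise recolour bundle $u$ to $C(s(u))$ using $g_u$. In both cases a failure is a solution. In the second case, swap this bundle to the right until it is next to bundle $s(u)$, merge so that it carries $[\Gamma]$, and swap it back.

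At the end, every slot contains the colour $1$, and we recolour all slots to $U$.
\end{proof}

\subsection{Step 2: Erasing Four Extrema}

From now on, a \emph{profile} is a sequence of \emph{entries} $h^+$ or $h^-$, each consisting of a height and a sign. Heights are rationals with a common denominator of polynomial bit-length. We require that neighbouring entries of equal height have equal signs. An entry is \emph{redundant} if it is identical to a neighbour, or if its height is strictly between the heights of its two neighbours. A legal step changes one interior entry in one of two ways.
\begin{itemize}
\item A \emph{reshape} replaces a redundant entry by another entry that is redundant there.
\item A \emph{drift} keeps the sign of the entry and moves its height in the direction of that sign. It must not reach or pass the height of a neighbour of the opposite sign.
\end{itemize}
Both preserve our requirement on profiles.

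If $e$ is repeated and followed by $e'$, then reshapes turn $e\cdots e\,e'$ into $e\,e'\cdots e'$, and back. We can therefore \emph{slide} a run of spare entries through any locally computable part of a profile.

A \emph{window} is an interval of positions. The two entries just outside it are its left and right \emph{ground}. It is \emph{empty} if it is filled with copies of its right ground. A \emph{block} is a window of the form
\[
\rho^+\ \ \nu^-\ \ c^-\ \ Z\ \ c^-\ \ \nu^-,\qquad \nu<b<c<\rho,
\]
where $Z$ is a nonempty, locally computable sequence of entries with sign $+$ and heights at most $b$.

\begin{lemma}\label{lem:block}
Let $\lambda$ be a given lower bound on the heights in $Z$. Suppose that the left ground is lower than $\lambda$ and the right ground is higher than $\rho$.
\begin{enumerate}
\item[(i)] Legal steps turn the empty window into the block.
\item[(ii)] Given an entry of $Z$ that is lower than $\nu$, legal steps turn the block into the empty window.
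\end{enumerate}
\end{lemma}

\begin{proof}
(i) From left to right, reshape all but the last two entries to $\lambda^+$. Drift the first entry up to $\rho$ and the entries of $Z$ up to their heights. Drift the second and third entries up to the height of the first entry of $Z$. Reshape the second and then the third entry to $c^-$, and drift the second down to $\nu$. Reshape the last two entries, in order, to $c^-$, and drift the last one down to $\nu$.

(ii) Let $z^+$ be the given entry. Drift all other entries of $Z$ up to $b$. Working outward from $z^+$, reshape them into copies of $z^+$. Since $z<\nu$, both entries $c^-$ can now drift down to $\nu$. This gives
\[
\rho^+\ \ \nu^-\ \ \nu^-\ \ z^+\cdots z^+\ \ \nu^-\ \ \nu^- .
\]
Reshape the third and then the second entry to $z^+$. Reshape the last two entries, from the right, into copies of the right ground. Drift all entries $z^+$ up to $\rho$. Finally, reshape the remaining entries, from the right, into copies of the right ground.
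\end{proof}

The next lemma is the core of the reduction. Its pattern cannot be erased by legal steps alone, because it contains an unbalanced bar.

\begin{lemma}\label{lem:erase}
There is a number $W$ of polynomial bit-length with the following property. Consider a window of length at least $W$ whose left and right grounds have heights $g_0$ and $g_1$.
\begin{enumerate}
\item[(i)] Let $g_0<h_2<h_4<h_3<h_1<g_1$, and let the window consist of $h_1^+h_2^-h_3^-h_4^+$ followed by copies of the right ground. There is a script that makes it empty.
\item[(ii)] Let $g_0<h_4<h_2<h_1<h_3<g_1$, and let the window consist of copies of the left ground. There is a script that turns its last four entries into $h_1^+h_2^-h_3^-h_4^+$ and restores the others.
\end{enumerate}
\end{lemma}

\begin{proof}
Reversing time, reversing the order of positions and negating heights, while keeping signs, preserves legal steps. It turns (i) into (ii), so we only prove (i).

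\paragraph{\bf Levels.}
Set $b=h_4$ and $c=h_3$. Let $(X_{t,1},\dots,X_{t,K})$ be the $t$-th row of Lemma~\ref{lem:rows}, starting at $t=0$. For $0\le y\le K$, choose levels $\rho(t,y)\in(h_1,g_1)$ that increase lexicographically in $(t,y)$. Also choose levels
\[
\lambda(t,1)<\nu(t,1)<\lambda(t,2)<\nu(t,2)<\dots<\lambda(t,K+1)<\nu(t,K+1)
\]
in $(g_0,h_2)$, such that all of these levels for $t+1$ are below all of those for $t$. Equally spaced values will do.

We represent row $t$ by $K$ consecutive blocks, followed by copies of the right ground. Block $y$ uses the levels $\rho(t,y)$ and $\nu(t,y)$. Its sequence $Z$ has two halves, each indexed by $U$, and the parity of $t$ determines which half is in use. In that half, entry $\gamma$ has height $\lambda(t,y)$ if $\gamma\in X_{t,y}$. All other entries of $Z$ have height $b$.

The left ground of block $y$ has height $\nu(t,y-1)$ or $g_0$, and its right ground has height $\rho(t,y+1)$ or $g_1$. So Lemma~\ref{lem:block} applies to it. Part (ii) of that lemma applies whenever we know a colour in $X_{t,y}$.

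\paragraph{\bf Start and end.}
Copy $h_4^+$ to the right to form $Z$. Append $c^-\nu(0,1)^-$ as in the proof of Lemma~\ref{lem:block}(i). Drift $h_1^+$ up to $\rho(0,1)$ and $h_2^-$ down to $\nu(0,1)$. This gives block $1$, which represents the empty set. Create blocks $2,\dots,K$, in this order, by Lemma~\ref{lem:block}(i). In the last row every set is $U$, so we can remove the blocks in the order $K,\dots,1$ by Lemma~\ref{lem:block}(ii).

\paragraph{\bf Recolouring.}
To pass from row $t$ to row $t+1$, first drift every ridge up to $\rho(t+1,y)$. Then process $y=1,\dots,K$ in order. When we reach block $y$, its left ground is already lower than $\lambda(t+1,y)$.

For each $\gamma\in X_{t+1,y}$ in turn, we lower entry $\gamma$ of the unused half to $\lambda(t+1,y)$. If $\pi_y(\gamma)\notin X_{t,y}$, this is a failure, and the iteration is a fault. Otherwise entry $\pi_y(\gamma)$ of the half in use is lower than the two valleys of the block. We then remove the block by Lemma~\ref{lem:block}(ii) and create it again, with the one entry changed, by Lemma~\ref{lem:block}(i).

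After going through all $\gamma\in U$, drift the old half up to $b$ and the two valleys down to $\nu(t+1,y)$.

This procedure does not need block $y$ to start with the levels of index $y$. It works if each block starts with any of the ridge levels for $t$ and any of the pairs $\lambda(t,y'),\nu(t,y')$.

\paragraph{\bf Exchange.}
Remove the block that represents $U$, and slide the other block into its place. In the vacated window, create a block representing $U$ with the levels $\rho(t,0)$, $\nu(t,K+1)$ and $\lambda(t,K+1)$. This is possible because $\rho(t,0)$ is below every other ridge, and $\lambda(t,K+1)$ is above every other valley. Then perform a recolouring with identity maps. It has no failures, and it brings all blocks to the levels for $t+1$.
\end{proof}

\subsection{Step 3: From a Falling Ridge to a Rising Ridge}

A profile is \emph{unimodal} if its heights strictly increase and then strictly decrease.

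\begin{lemma}\label{lem:film}
There is a script that leads from a unimodal profile whose highest entry has sign $-$ to a unimodal profile whose highest entry has sign $+$. Its two end entries never change and are always lower than all other entries.
\end{lemma}

\begin{proof}
Let $c_k=N+4-k$ for $0\le k\le N+1$. The end entries have height $-c_0-1$, and we omit them below. Start with heights that strictly increase from $(-c_0)^+$ to $c_0^-$. From the right, reshape this into $(-c_0)^+$ followed by a run of entries $c_0^-$. We choose the run to have length $W+20N+20$. Its spare entries serve as workspace.

\paragraph{\bf Creation.}
For $k=1,\dots,N+1$, the workspace lies between grounds of heights $-c_{k-1}$ and $c_{k-1}$. Fill it with copies of the left ground, and use Lemma~\ref{lem:erase}(ii) to create
\[
1^+\ (-1)^-\ c_k^-\ (-2)^+ .
\]
Drift $(-1)^-$ down to $-c_k$, and slide the workspace to lie between $(-c_k)^-$ and $c_k^-$. At the end, omitting the workspace in the middle, the profile is
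\[
(-c_0)^+\quad 1^+(-c_1)^-\ \cdots\ 1^+(-c_{N+1})^-\qquad c_{N+1}^-(-2)^+\ \cdots\ c_1^-(-2)^+\quad c_0^- .
\]

\paragraph{\bf Losing one valley.}
Drift each $c_k^-$ down to $3=c_{N+1}$, and fill the workspace with copies of $3^-$. The right part of the profile is now a run of entries $3^-$, interrupted by entries $(-2)^+$ at positions $2,4,\dots,2(N+1)$ from the right. Regard an entry $(-2)^+$ at position $2y$ from the right as a token at $y$. Four reshapes move a token to an adjacent empty position. By Lemma~\ref{lem:tokens}, we can reduce the number of tokens to $N$.

\paragraph{\bf Erasure.}
For $k=N+1,\dots,2$, slide the workspace to the right of the leftmost remaining token. Drift the entry $3^-$ just left of this token down to $0$. We now have
\[
1^+\ (-c_k)^-\ 0^-\ (-2)^+
\]
followed by copies of $3^-$, with left ground $(-c_{k-1})^-$. Since $-c_{k-1}<-c_k<-2<0<1<3$, Lemma~\ref{lem:erase}(i) erases these four entries.

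After these $N$ rounds, no token remains. The profile is $(-c_0)^+\,1^+\,(-c_1)^-$ followed by a run of entries $3^-$. Drift this run down to $-c_1$. From the left, reshape the entries after $1^+$ so that their heights strictly decrease. The result is unimodal, with highest entry $1^+$.
\end{proof}

\subsection{Step 4: From Profiles to Functions}

\begin{lemma}\label{lem:toarray}
We can compute a fenced array whose first and last profiles are unimodal, such that the highest entry of the first has $\sigma(0,\cdot)=-1$, the highest entry of the last has $\sigma(T-1,\cdot)=1$, and every defect yields a solution in polynomial time.
\end{lemma}

\begin{proof}
Scale the heights in Lemma~\ref{lem:film} to integers. If the script has $S$ steps, let $T=3S$ and $\Lambda=4T+20$. At time $t$, we represent an entry $h^{\pm}$ by
\[
\Lambda h\pm2t .
\]
Entries of different heights keep their strict order, and identical entries move together.

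Step $k$ of the script occupies the times $3k,\dots,3k+3$. We use the old profile at times $3k$ and $3k+1$, and the new profile at times $3k+2$ and $3k+3$. There is one modification. In a reshape, if the changing entry is identical to a neighbour at time $3k+1$ or $3k+2$, we shift its value at that time by $1$ toward its other neighbour. This is well defined: if the two neighbours have the same height, then no reshape can change the entry.

Consider the legal and idle steps. Except in the middle third of a reshape, every value moves strictly in the direction of the sign of its entry, since it changes by $2$, by $2\pm1$, or by a drift plus $2$ in that direction. Outside this exception, a cell between entries of equal sign is regular in time. A cell between entries of opposite signs is regular in space, because they keep their strict order. In the middle third of a reshape, the changing entry stays strictly between its neighbours. Its two cells, and its vertices at times $3k+1$ and $3k+2$, are therefore regular in space. Every other vertex is regular in time.

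So every defect lies within the times occupied by a fault, which gives a solution.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $H\colon\mathbb Z^2\to\mathbb Z$ be locally computable, with neighbouring entries differing by at most $B\ge1$. Let $0<w\le1/(8B)$, and let $f(x)$ be the average of the bilinear interpolant of $H$ over the box $x+[-w,w]^2$. Then $\nabla f$ is $O(B/w)$-Lipschitz, and on any square of exponential size $f$ and $\nabla f$ have efficiently constructible circuits.

If $\|\nabla f(x)\|_\infty<1/2$, then the box meets an irregular cell, contains an irregular vertex, or meets an edge with equal values whose endpoints are irregular.
\end{lemma}

We prove this lemma in Appendix~\ref{app:smooth}.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take the array of Lemma~\ref{lem:toarray}.

\paragraph{\bf Min-max.}
Extend it to $\mathbb Z^2$ by~\eqref{eq:extend}. This creates no defects. Indeed, the array is fenced, and the only entries of the first and last profiles that are not regular in space are the two highest ones, which are regular in time.

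Smooth the array by Lemma~\ref{lem:smooth}, and restrict $f$ to $[-1,T+1]\times[-1,M+1]$. On the sides $x_1=-1$ and $x_1=T+1$, we have $\partial_1f=-1$ and $\partial_1f=1$, respectively. On the sides $x_2=-1$ and $x_2=M+1$, we have $\partial_2f=1$ and $\partial_2f=-1$. So for $\eps=1/4$ there is no $\eps$-KKT point on the boundary, and every $\eps$-KKT point lies next to a defect. Rescaling the rectangle to $[-1,1]^2$ only increases the magnitudes of the partial derivatives.

\paragraph{\bf Potentials.}
Extend the array instead by $H(t,i)=H(\bar t,\bar\imath)-|t-\bar t|-|i-\bar\imath|$. The only new defects are two peaks $a_1,a_2$, at the highest entries of the first and last profiles. Smooth with $w=r/(16B)$, where $r=1/(8B)$.

Within distance $1/(4B)$ of a peak in each coordinate, each partial derivative of the interpolant points toward the peak and has magnitude at least $1/2$. For $x\in\partial B_r(a_i)$, one coordinate of $x-a_i$ has magnitude at least $r/\sqrt2$. It contributes at most $-r/3$ to $\langle\nabla f(x),x-a_i\rangle$. The other coordinate contributes at most $Bw=r/16$. So this inner product is at most $-r/4$.

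Let $R=10B(T+M+2)$. For $x\in\partial B_R(0)$, the coordinate of larger magnitude contributes at most $-R/\sqrt2$ to $\langle\nabla f(x),x\rangle$, and the other contributes at most $B(T+M+1)$. The boundary conditions thus hold with all signs $-1$ and $\delta=r/4$.

Outside the two small discs, the box contains no peak, and no edge at a peak has equal values. By Lemma~\ref{lem:smooth}, every point with $\|\nabla f\|\le1/4$ lies next to a defect of the original array, and so yields a solution.
\end{proof}

The reduction in~\cite[Section~5.2]{GGH25} starts from min-max instances without boundary solutions. It therefore transfers our hardness result to the formulation used there, in which the potential is a sum of two radially decreasing functions.

\section{Separations in the Black-Box Model}

In the black-box model, circuits are replaced by oracles, and a reduction may make polynomially many queries to compute each entry of the new instance or to decode a solution. All our reductions are of this kind. It remains to locate the class, which we do by combining known results.

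\begin{theorem}
In the black-box model, $\ppad\not\subseteq\cpls$ and $\ppad\cap\cpls\not\subseteq\pls$. Consequently, $\cls\subsetneq\ppad\cap\cpls\subsetneq\ppad$ relative to an oracle.
\end{theorem}

\begin{proof}
If a problem has a black-box reduction to \colpls, then the formula stating that it has no solution has bounded-depth Frege refutations of quasi-polynomial size~\cite{KST07,DR23}. For the bijective pigeonhole principle, such refutations require exponential size~\cite{PBI93,KPW95}. This proves the first statement.

A problem lies in black-box \pls\ exactly when its formula has resolution refutations of polylogarithmic width; see~\cite{GHJ24}. Consider the problem of solving one of two given instances, one of \pigeon\ and one of \colpls. It lies in $\ppad\cap\cpls$, and its formula is the conjunction of two formulas on disjoint variables. If neither formula has a refutation of a given width, then their conjunction has none, because the two winning strategies in the width game of~\cite{AD08} can be played side by side; see also~\cite{HKT24}. Neither formula has polylogarithmic width, by the first statement and by~\cite{KST07,Tha16}. This proves the second statement.

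Black-box separations hold relative to a generic oracle~\cite{BCE98}, and $\cls=\ppad\cap\pls\subseteq\ppad\cap\cpls$ holds relative to every oracle.
\end{proof}

\appendix

\section{Smoothing an Array}\label{app:smooth}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\widetilde H$ be the bilinear interpolant. The gradient of $f$ is the average of $\nabla\widetilde H$ over the box. The partial derivatives of $\widetilde H$ are bounded by $B$, so $\nabla f$ is $O(B/w)$-Lipschitz. We can write
\[
f(x)=\sum_{t,i}H(t,i)\,\beta(x_1-t)\,\beta(x_2-i),
\]
where $\beta$ is the hat function averaged over $[-w,w]$. The function $\beta$ is piecewise quadratic, and at most nine terms are nonzero at any point. Circuits for $f$ and $\nabla f$ are obtained by extracting the integer parts of $x_1$ and $x_2$, evaluating these entries of $H$, and evaluating a polynomial of constant degree, as in~\cite{FGHS22}.

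On a cell, $\partial_1\widetilde H$ interpolates linearly in $x_2$ between two differences of $H$, with slope at most $2B$ in magnitude. The same holds with the coordinates exchanged. Suppose that none of the three alternatives in the lemma holds. We show that some partial derivative of $\widetilde H$ has constant sign and magnitude at least $1/2$ almost everywhere on the box. There are three cases.
\begin{itemize}
\item \emph{The box lies in one cell.} The cell is regular, so one partial derivative has constant sign and magnitude at least $1$.
\item \emph{The box contains a vertex.} The vertex is regular, say in time. Throughout the box, $\partial_1\widetilde H$ is within $4Bw\le1/2$ of one of two nonzero integers of the same sign.
\item \emph{The box meets exactly two cells.} By symmetry, assume that their common edge joins $(t,i)$ and $(t,i+1)$. If $\tau(t,i)\ne0$, then $\partial_2\widetilde H$ is within $1/2$ of a fixed nonzero integer throughout the box. If $\tau(t,i)=0$, then both cells are regular in time, and so is an endpoint of the edge. Hence $\partial_1\widetilde H$ has the same sign on both cells, with magnitude at least $1$.
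\end{itemize}
Averaging over the box gives $\|\nabla f(x)\|_\infty\ge1/2$.
\end{proof}

\end{document}
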